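\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\sph}{\mathbf{S}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\x}{\times}
\newcommand{\In}{\subseteq}
\newcommand{\ve}{\varepsilon}
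\newcommand{\vphi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Flat sphere bundles and analytic non-negative curvature]{Flat sphere bundles and real-analytic metrics of non-negative sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In each dimension at least $30$, a closed manifold is constructed which carries a smooth Riemannian metric of non-negative sectional curvature, but no real-analytic one.  The examples are free isometric quotients of cohomogeneity-one manifolds, while no symmetry is assumed of the metrics which are excluded.  As a consequence, no Ricci flow on these manifolds is non-negatively curved at any positive time.
\end{abstract}

\maketitle

A Riemannian metric is called \emph{real-analytic} if its coefficients are analytic functions in some analytic atlas compatible with the smooth structure.  On a closed manifold such metrics are $C^\infty$-dense, so that an open condition like positive sectional curvature can be satisfied analytically as soon as it can be satisfied smoothly.  This argument fails for non-negative sectional curvature, and the two classical sources of examples (see \cite{Zi}) behave quite differently.  Isometric quotients of compact Lie groups are analytic.  The gluing constructions of Cheeger \cite{Ch}, of Grove and Ziller \cite{GZ} and of Goette, Kerin and Shankar \cite{GKS}, on the other hand, yield metrics which are products on an open set and are, in general, not analytic.  This may be merely a feature of the construction, as for the exotic $7$-spheres, on which positive curvature has recently been announced \cite{HLY}.  The question is whether it always is, that is, whether every closed manifold with a smooth metric of non-negative curvature also has an analytic one.

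\begin{theorem}
\label{T:thmA}
For every $n \geq 30$ there is a closed $n$-dimensional manifold which admits a smooth Riemannian metric of non-negative sectional curvature, but no real-analytic metric of non-negative sectional curvature.
\end{theorem}

The closest earlier result is due to Verdiani and Ziller \cite{VZ}.  They found infinitely many $7$-manifolds with a cohomogeneity-one action of $\SO(4)$ which admit a smooth, but no analytic, \emph{invariant} metric of non-negative curvature.  Their proof exhibits a Jacobi field, induced by the action, which is parallel along only part of a geodesic, and it says nothing about metrics which are not invariant.  Theorem \ref{T:thmA} appears to be the first obstruction of this kind which depends on the manifold alone.  It shows, in particular, that non-negatively curved metrics cannot always be approximated by analytic ones.  It also bears on the relation between non-negative curvature and complexifications studied in \cite{LS, To}.  Lempert and Sz\H{o}ke \cite{LS} proved that an analytic metric whose Grauert tube is entire has non-negative curvature, whereas the non-negatively curved manifolds of Theorem \ref{T:thmA} carry no metric with entire Grauert tube.

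The obstruction depends only on the homotopy type, and the failure of analyticity always takes the same form.

\begin{theorem}
\label{T:thmB}
There is a flat $\sph^5$-bundle $M^{30}$ over a closed, flat, $25$-dimensional manifold with the following properties.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $M^{30}$ admits a smooth metric of non-negative sectional curvature.
\item Every complete manifold of non-negative sectional curvature which is homotopy equivalent to $M^{30}$ contains an immersed, totally geodesic $2$-sphere which is flat on a non-empty open set.  In particular, its metric is not real-analytic.
\end{enumerate}
\end{theorem}

The construction resembles that of \cite{GKS}.  There one starts from a cohomogeneity-one manifold with singular orbits of codimension two, allows its natural base to be an orbifold with a cone singularity along the image of a singular orbit, and divides by a subgroup which nevertheless acts freely.  Here the cohomogeneity-one manifold is $\Sigma \x T^{25}$, where $\Sigma$ is a Brieskorn $5$-sphere, equipped with a metric from \cite{GZ} and Seifert fibred over $\CP^2$ with cone angle $2\pi/3$ along a conic.  The subgroup is finite.  In \cite{GKS} the exceptional fibres contribute to the Eells-Kuiper invariant.  In the present situation they form a totally geodesic submanifold, which meets a totally geodesic $2$-sphere in two disjoint circles.  The annulus between the circles is flat, by the Gauss-Bonnet Theorem.

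The main difficulty is to find this configuration in an arbitrary metric.  By the splitting theorem of Cheeger and Gromoll \cite{CG}, a non-negatively curved metric on $M^{30}$ determines an isometric action of $\pi_1(M^{30})$ on a non-negatively curved $5$-sphere.  This way of obtaining restrictions from a flat factor goes back to \cite{CG}, and has been developed in \cite{OW, Wi, BeK}.  The action need not resemble the one used to define $M^{30}$, but it has the same characteristic classes.  The flat base is chosen so that three of these classes force the hypotheses of the following theorem.

\begin{theorem}
\label{T:thmC}
Let $N$ be a closed manifold of non-negative sectional curvature which is homotopy equivalent to $\sph^5$, and let $K$ and $L$ be finite groups of isometries of $N$ which centralise one another.  Suppose that
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $K$ preserves the orientation of $N$, while $L$ does not;
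\item some element of order three in $L$ has a fixed point;
\item there is a $2$-subgroup $P \In K$ which has no common fixed point on $N$ and lies in the kernel of every homomorphism $K \to \Or(2)$.
\end{enumerate}
Then $N$ contains a totally geodesic $2$-sphere on which there are two disjoint, simple, closed geodesics.
\end{theorem}

Closed examples on which the Ricci flow fails to preserve non-negative sectional curvature were given by B\"ohm and Wilking \cite{BW} and, in all dimensions at least four, by Bettiol and Krishnan \cite{BK}.  These results concern particular initial metrics.  As the flow makes every metric analytic \cite{Ba}, Theorem \ref{T:thmA} yields manifolds on which there is no good choice of initial metric.

\begin{corollary}
\label{C:Ricci}
Let $g(t)$, $t \in [0,t_0)$, be any solution of the Ricci flow on one of the manifolds of Theorem \ref{T:thmA}.  Then $g(t)$ has a plane of negative sectional curvature for every $t \in (0,t_0)$.
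\end{corollary}

The manifold $M^{30}$ is finitely covered by $\sph^5 \x T^{25}$, and its infinite fundamental group is essential to the argument.  Whether there is an example with finite fundamental group is not decided here, and no attempt has been made to minimise the dimension.

The article has three sections.  Section \ref{S:Prelim} collects what is needed about cohomogeneity-one manifolds, non-negative curvature, finite group actions and spherical fibrations.  In Section \ref{S:Constr} the manifold $M^{30}$ is defined and its characteristic classes are computed.  Section \ref{S:Metrics} deals with arbitrary non-negatively curved metrics and contains the proofs of the results above.


\section{Preliminaries}
\label{S:Prelim}

Throughout, curvature means sectional curvature and $\Z_p = \Z/p\Z$.  A \emph{Bieberbach group} is a discrete group of isometries of $\R^m$ which acts freely and with compact quotient.  Its translations form a lattice of finite index.

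\subsection{Cohomogeneity-one manifolds} \hspace*{1mm}\\
\label{SS:Cohom1}

Suppose that a compact Lie group $G$ acts on a closed, connected manifold with orbit space an interval.  The orbits over the end points are called \emph{singular}.  The only existence result required is the following.

\begin{thm}[\cite{GZ}]
\label{T:GZ}
If both singular orbits have codimension two, then there is a smooth, $G$-invariant metric of non-negative sectional curvature.
\end{thm}

The group $G$ need not be connected.  Indeed, the manifold is a union of two disk bundles $G \x_{K_\pm} \DD^2$ along a principal orbit $G/H$.  One stretches a bi-invariant metric on $G$ by the factor $\frac43$ in the direction of the circle $K_\pm/H$, which is $\Ad(K_\pm)$-invariant, and takes the product with a suitable $\Or(2)$-invariant metric on $\DD^2$.  The quotient metrics are then non-negatively curved, and near the boundary each is the product of an interval with the same normal homogeneous metric on $G/H$; see also \cite[Sec.\ 2]{Zi}.

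\subsection{Non-negative curvature and the fundamental group} \hspace*{1mm}\\
\label{SS:Split}

The following theorem combines the Soul Theorem with the splitting theorem for closed manifolds.

\begin{thm}[\cite{CG}]
\label{T:CG}
A complete, connected manifold of non-negative curvature contains a closed, totally geodesic submanifold $X$ whose inclusion is a homotopy equivalence.  The universal cover of $X$ is isometric to a product $N \x \R^k$, with $N$ closed and simply connected, and $\Isom(N \x \R^k) = \Isom(N) \x \Isom(\R^k)$.
\end{thm}

The action of the deck group on $N$ can be deformed to an action of a finite group.  This observation is due to Wilking \cite{Wi}.  A proof of the version needed here is included for completeness.

\begin{lem}
\label{L:finite}
Every homomorphism $\rho$ from a Bieberbach group $\Pi$ to a compact Lie group can be joined, by a smooth path of homomorphisms, to one with finite image.
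\end{lem}

\begin{proof}
Write $\gamma(y) = A_\gamma y + b_\gamma$ for $\gamma \in \Pi$ and $y \in \R^m$.  Since $\Pi$ is virtually abelian, the identity component $T$ of the closure of $\rho(\Pi)$ is a torus.  Let $\mathfrak t$ be its Lie algebra.  The translations in $\rho^{-1}(T)$ form a lattice $\Lambda \In \R^m$, which is normal in $\Pi$ and of finite index $d$.

Choose a linear map $\ell_0 : \R^m \to \mathfrak t$ with $\exp \ell_0(\lambda) = \rho(\lambda)$ for all $\lambda \in \Lambda$.  Each of the maps $\Ad_{\rho(\gamma)} \circ \, \ell_0 \circ A_\gamma^{-1}$, $\gamma \in \Pi/\Lambda$, has the same property.  Hence their average $\ell$ satisfies
$$
\ell \circ A_\gamma = \Ad_{\rho(\gamma)} \circ \, \ell \quad \text{and} \quad \exp \ell(d\lambda) = \rho(d\lambda)
$$
for all $\gamma \in \Pi$ and $\lambda \in \Lambda$.  As $b_{\gamma\delta} = b_\gamma + A_\gamma b_\delta$, the first identity shows that $\gamma \mapsto \exp(-s \, \ell(b_\gamma)) \, \rho(\gamma)$ is a homomorphism for each $s \in [0,1]$.  By the second, it is trivial on $d\Lambda$ when $s = 1$.
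\end{proof}

\subsection{Non-negative curvature in dimensions two and three} \hspace*{1mm}\\
\label{SS:LowDim}

It is convenient to have a name for the configuration in Theorem \ref{T:thmC}.

\begin{defn}
A \emph{banded sphere} is a $2$-sphere with a smooth metric of non-negative curvature on which there are two disjoint, simple, closed geodesics.
\end{defn}

\begin{lem}
\label{L:band}
A banded sphere is flat on a non-empty open set.  If it admits a totally geodesic, isometric immersion into a Riemannian manifold $(X,g)$, then $g$ is not real-analytic.
\end{lem}

\begin{proof}
The two geodesics bound an annulus.  By the Gauss-Bonnet Theorem, the annulus has total curvature zero, hence is flat, while the curvature is positive at some other point of the sphere.  Join an interior point of the annulus to such a point by a geodesic.  Its image is a geodesic of $X$, along which the tangent planes of the sphere are parallel.  The sectional curvature of these planes vanishes on an interval, but not identically.  If $g$ were analytic, then so would be its geodesics and the parallel fields along them, and this curvature would be an analytic function of arc length.
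\end{proof}

\begin{lem}
\label{L:three}
Let $Z$ be a closed, connected $3$-manifold of non-negative curvature with $b_1(Z) = 0$.  Then $(\Z_2)^3$ cannot act freely and isometrically on $Z$.
\end{lem}

\begin{proof}
The quotient $Y$ would be a closed, non-negatively curved $3$-manifold with $b_1(Y) = 0$, hence orientable, whose fundamental group surjects onto $(\Z_2)^3$.  By \cite{Ha}, a closed $3$-manifold of non-negative Ricci curvature is diffeomorphic to a quotient of $\sph^3$, $\sph^2 \x \R$ or $\R^3$ by a group of isometries of the standard metric.  Given $b_1(Y) = 0$, this leaves the spherical space forms, $\RP^3 \# \RP^3$ and the Hantzsche-Wendt manifold; see \cite{Wo}.  In the first case, a Sylow $2$-subgroup of $\pi_1(Y)$ is cyclic or generalised quaternion, hence is generated by two elements, and it surjects onto every quotient of $\pi_1(Y)$ which is a $2$-group.  In the other two cases, $H_1(Y;\Z)$ is $\Z_2 \oplus \Z_2$ or $\Z_4 \oplus \Z_4$.  Thus $(\Z_2)^3$ is never a quotient of $\pi_1(Y)$.
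\end{proof}

\subsection{Fixed-point sets of finite groups} \hspace*{1mm}\\
\label{SS:Smith}

If $Q$ is a group of isometries of a Riemannian manifold $X$, or a single isometry, then $X^Q$ denotes the fixed-point set.  Its components are totally geodesic, and it is invariant under the normaliser of $Q$.  The standard facts below will be used repeatedly; see \cite{Br} and, for (F4), \cite[Ch.\ XIII]{Bo}.  In them, $p$ is a prime and $N$ is a closed Riemannian manifold homotopy equivalent to $\sph^5$.

\begin{enumerate}[label=(F\arabic*)]
\item Let $g$ be an isometry of a closed, connected, oriented manifold $X$.  The components of $X^g$ have even codimension if $g$ preserves the orientation, and odd codimension otherwise.  Moreover, $\chi(X^g)$ is the Lefschetz number of $g$.  In particular, if $X$ is an odd-dimensional rational homology sphere and $g$ reverses the orientation, then $\chi(X^g) = 2$.

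\item If a finite $p$-group $Q$ acts smoothly on a compact manifold $X$, possibly with boundary, then $\chi(X^Q) \equiv \chi(X)$ mod $p$.

\item If $Q \In \Isom(N)$ is a finite $p$-group, then either $N^Q$ is empty, in which case set $n(Q) = -1$, or $N^Q$ is a closed, orientable manifold of some dimension $n(Q)$ with the $\Z_p$-homology of $\sph^{n(Q)}$.  In the latter case it is also a rational homology sphere.  If $p$ is odd, then $n(Q)$ is odd.

\item If $Q \cong \Z_p \x \Z_p$, then the \emph{Borel formula}
$$
5 - n(Q) = \sum_{C} \big( n(C) - n(Q) \big)
$$
holds, where $C$ runs over the subgroups of $Q$ of order $p$.
\end{enumerate}

Recall also that a finite $3$-group with no subgroup $\Z_3 \x \Z_3$ is cyclic.  By (F4), this applies to every finite $3$-group acting freely on $N$.

\subsection{Characteristic classes of actions on spheres} \hspace*{1mm}\\
\label{SS:Classes}

An action of a discrete group $\Gamma$ on a homotopy $5$-sphere $N$ determines the spherical fibration $E\Gamma \x_\Gamma N \to B\Gamma$.  Three of its characteristic classes will be needed (cf.\ \cite{MS}).  The first two are the orientation character and the mod $2$ Euler class,
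$$
w \in \Hom(\Gamma, \Z_2) \quad \text{and} \quad e \in H^6(\Gamma; \Z_2),
$$
the latter being the restriction of the mod $2$ Thom class to the zero section of the fibrewise cone.  If $w = 0$, there is also a Thom class $U$ with coefficients in $\Z_3$, and the first Wu class
$$
q \in H^4(\Gamma; \Z_3)
$$
is defined by $\mathcal P^1 U = q \, U$, where $\mathcal P^1$ is the Steenrod power.  The mod $3$ Euler class $e_3$ then satisfies $\mathcal P^1 e_3 = q \, e_3$.  For the sphere bundle of a sum of three complex line bundles $\lambda_i$, the Cartan formula gives $q = \sum c_1(\lambda_i)^2$ mod $3$.

These classes are natural with respect to homomorphisms of groups.  If $\Gamma$ has a fixed point, then the fibration has a section and $e = 0$.  A fibrewise map of degree $d$ between two such fibrations multiplies the Thom class by $d$.  Hence it preserves $w$ if $d \neq 0$, it preserves $e$ if $d$ is odd, and it preserves $q$ if $d$ is prime to $3$.  Finally, if $\Gamma$ is finite, then restriction to a Sylow $p$-subgroup is injective on $H^*(\Gamma; \Z_p)$.

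\begin{lem}
\label{L:detect}
Let a finite group $\Gamma$ act effectively and isometrically on a homotopy $5$-sphere $N$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $e \neq 0$, then a Sylow $2$-subgroup of $\Gamma$ has no common fixed point.
\item If $w = 0$ and $q \neq 0$, then some element of order three has a fixed point.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is immediate from the remarks above.  If the conclusion of (b) fails, then a Sylow $3$-subgroup $R$ acts freely, hence is cyclic.  As $q|_R \neq 0$, it is non-trivial, and the even part of $H^*(R;\Z_3)$ is a polynomial ring $\Z_3[t]$ with $\deg t = 2$.  The total space of the fibration over $BR$ is homotopy equivalent to the $5$-manifold $N/R$.  By the Gysin sequence, multiplication by $e_3|_R$ is an isomorphism in high degrees, and so $e_3|_R = \pm t^3$.  But then $q|_R \cdot t^3 = \mathcal P^1(t^3) = 3t^5 = 0$, contradicting $q|_R \neq 0$.
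\end{proof}


\section{Construction and characteristic classes}
\label{S:Constr}

\subsection{The Brieskorn sphere} \hspace*{1mm}\\
\label{SS:Brieskorn}

With the notation $z = (z_1, z_2, z_3)$, let
$$
\Sigma = \{ (z_0, z) \in \C \x \C^3 \mid z_0^3 + z_1^2 + z_2^2 + z_3^2 = 0, \ |z_0|^2 + |z|^2 = 1 \}.
$$
This manifold is diffeomorphic to $\sph^5$ \cite{Bri}.  The group $G = \Or(2) \x \SO(3)$ acts on it via
$$
\zeta \cdot (z_0, z) = (\zeta^2 z_0, \zeta^3 z), \quad \tau_0 \cdot (z_0, z) = (\bar z_0, \bar z), \quad A \cdot (z_0, z) = (z_0, Az),
$$
where $\zeta \in \sph^1 = \SO(2)$, $\tau_0 \in \Or(2)$ is a reflection and $A \in \SO(3)$.  Being the restriction of an anti-holomorphic involution of a complex $3$-fold, $\tau_0$ reverses the orientation of $\Sigma$.  The next lemma is implicit in \cite{GZ}, where this action was used to equip the homotopy $\RP^5$'s with non-negative curvature.

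\begin{lem}
\label{L:SigmaMetric}
There is a smooth, $G$-invariant metric $g_{GZ}$ of non-negative curvature on $\Sigma$.
\end{lem}

\begin{proof}
Every orbit contains a point with $z_0 = r \geq 0$.  Writing $z = x + iy$, with $x, y \in \R^3$, the equations of $\Sigma$ at such a point become
$$
x \perp y, \qquad 2|x|^2 = 1 - r^2 - r^3, \qquad 2|y|^2 = 1 - r^2 + r^3.
$$
Therefore the orbits are the level sets of $|z_0| : \Sigma \to [0, r_0]$, where $r_0^2 + r_0^3 = 1$.  The orbit over $0$ is diffeomorphic to $\SO(3)$, and that over $r_0$ is an $\sph^2$-bundle over a circle.  Both have codimension two, so Theorem \ref{T:GZ} applies.
\end{proof}

Let $\omega = e^{2\pi i/3}$.  The circle action is almost free, and its exceptional orbits make up the singular orbit $\{z_0 = 0\}$.  This is the fixed-point set of the element $c_0 \in \SO(2)$ of order three given by
$$
c_0 \cdot (z_0, z) = (\omega z_0, z).
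$$
Note that $\tau_0 c_0 \tau_0 = c_0^{-1}$.  Let $V_0 \In \SO(3)$ be the Klein four-group of diagonal matrices, and let $a \in \SO(3)$ be a cyclic permutation of the coordinates.

The following observation is the model for Theorem \ref{T:thmC}.  It shows that the phenomenon discovered in \cite{VZ} already occurs for a group of order six.

\begin{prop}
\label{P:S3}
Let $\sigma_0 = \diag(-1,-1,1) \in V_0$.  Then $\Sigma$ admits a smooth, but no real-analytic, metric of non-negative curvature which is invariant under the group of order six generated by $c_0$ and $\tau_0\sigma_0$.
\end{prop}

\begin{proof}
Existence is Lemma \ref{L:SigmaMetric}.  The fixed-point set of $\tau_0\sigma_0$ consists of the unit vectors $(x_0, ix_1, ix_2, x_3)$, $x_j \in \R$, with $x_0^3 = x_1^2 + x_2^2 - x_3^2$.  Radial projection of $(x_1, x_2, x_3)$ maps it homeomorphically onto $\sph^2$.  It meets the fixed-point set of $c_0$ in the two circles $x_1^2 + x_2^2 = x_3^2 = \frac12$.  For any invariant metric of non-negative curvature it is therefore a totally geodesic banded sphere, and Lemma \ref{L:band} applies.
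\end{proof}

The action on $\Sigma$ will be compared with two different linear actions, one at each of the primes $2$ and $3$.

\begin{lem}
\label{L:compare}
Let $\sph^5 \In \C^3$ be the unit sphere.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item There is a map $\Sigma \to \sph^5$ of degree $\pm 3$ which is $\SO(3)$-equivariant, where $\SO(3)$ acts on $\C^3 = \R^3 \oplus \R^3$ in the standard way.
\item There is a map $\Sigma \to \sph^5$ of degree $\pm 2$ which intertwines $c_0$ with $\diag(\omega, 1, 1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Project the hypersurface $z_0^3 + z_1^2 + z_2^2 + z_3^2 = 0$ to $\C^3$ by forgetting $z_0$, respectively $z_3$.  These projections are proper, holomorphic, branched coverings with three, respectively two, sheets, and only the origin is mapped to the origin.  Restricting them to $\Sigma$ and normalising yields the required maps.
\end{proof}

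\subsection{Two Bieberbach groups} \hspace*{1mm}\\
\label{SS:Bieberbach}

The first group will map onto $\langle c_0, \tau_0 \rangle \In \Or(2)$.  Let $\Pi_1$ be the group of isometries of $\C^2 \x \R^2$ generated by the translations in $\Z[\omega]^2 \In \C^2$ and the two commuting maps
\begin{align*}
u(\zeta_1, \zeta_2, y_1, y_2) &= (-\omega \zeta_1, -\zeta_2, y_1 + 1, y_2), \\
v(\zeta_1, \zeta_2, y_1, y_2) &= (\zeta_1, \omega \zeta_2, y_1, y_2 + 1).
\end{align*}
Then $\Pi_1 = \Z[\omega]^2 \rtimes \Z^2$ is a Bieberbach group of dimension $6$.  If $\ve : \Z[\omega] \to \Z_3$ is the ring homomorphism with $\ve(\omega) = 1$, then
\begin{equation}
\label{E:rho1}
(m_1, m_2) \mapsto c_0^{\, \ve(m_1) + \ve(m_2)}, \qquad u \mapsto \tau_0, \qquad v \mapsto 1
\end{equation}
defines a homomorphism $\Pi_1 \to \Or(2)$.  Indeed, conjugation by $u$ changes the sign of $\ve(m_1) + \ve(m_2)$, whereas conjugation by $v$ preserves it.  Let $\Pi_1^+$ be the subgroup of index two generated by $\Z[\omega]^2$, $u^2$ and $v$.

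\begin{lem}
\label{L:Wu}
For the action of $\Pi_1$ on $\Sigma$ given by \eqref{E:rho1}, the kernel of $w$ is $\Pi_1^+$, and the class $q \in H^4(\Pi_1^+; \Z_3)$ is non-zero.
\end{lem}

\begin{proof}
The first statement is clear.  Since the linear part of $u^2$ on $\C^2$ is $\diag(\omega^2, 1)$, there is a product decomposition
$$
\Pi_1^+ = (\Z[\omega] \rtimes_{\omega^2} \Z) \x (\Z[\omega] \rtimes_{\omega} \Z)
$$
into two Bieberbach groups of dimension $3$.  Each factor has abelianisation $\Z_3 \oplus \Z$, and the character to $\Z_3$ induced by $\ve$ is non-trivial on the torsion summand.  This character does not lift to $\Z_9$, so its Bockstein $t_i$, $i = 1,2$, is a non-zero class of degree two in the $\Z_3$-cohomology of the $i^{\text{th}}$ factor.

By Lemma \ref{L:compare}(b), $q$ is the Wu class of the sphere bundle of $\lambda \oplus \C^2$, where $\lambda$ is the flat line bundle with holonomy $\omega^{\ve(m_1) + \ve(m_2)}$.  As $c_1(\lambda) \equiv \pm (t_1 + t_2)$ mod $3$, and $t_i^2 = 0$ for dimension reasons, the K\"unneth formula gives $q = 2 \, t_1 t_2 \neq 0$.
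\end{proof}

The second group will map onto the tetrahedral group $\langle V_0, a \rangle \In \SO(3)$.  It is assembled from fundamental groups of real Bott manifolds (cf.\ \cite{KM}).  For $1 \leq i \leq n$, let $s_i$ be the isometry of $\R^n$ which replaces $y_i$ with $y_i + 1$ and, if $i < n$, replaces $y_{i+1}$ with $-y_{i+1}$.  Then
\begin{equation}
\label{E:Bott}
s_i s_{i+1} s_i^{-1} = s_{i+1}^{-1} \quad \text{and} \quad s_i s_j = s_j s_i \ \text{ for } |i - j| \geq 2.
\end{equation}
Hence every element of $J_n = \langle s_1, \dots, s_n \rangle$ can be written as $s_1^{k_1} \cdots s_n^{k_n}$, and it translates $y_i$ by $k_i$ if $k_i$ is the first non-zero exponent.  Since $2\Z^n \In J_n \In \Z^n \rtimes \{\pm 1\}^n$, it follows that $J_n$ is a Bieberbach group.  Let $\xi_n \in H^1(J_n; \Z_2)$ be the character $k_n$ mod $2$.

\begin{lem}
\label{L:Bott}
The class $(\xi_n)^n$ is non-zero.  Moreover, $J_n$ has an automorphism which induces inversion on its abelianisation.
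\end{lem}

\begin{proof}
The first claim is clear for $n = 1$.  For $n \geq 2$, let $\lambda$ be the real line bundle over $\R^{n-1}/J_{n-1}$ with $w_1(\lambda) = \xi_{n-1}$.  Assigning to $y \in \R^n$ the line spanned by $(\cos \pi y_n, \sin \pi y_n)$ identifies $\R^n/J_n$ with the projective bundle of $\R \oplus \lambda$, in such a way that the tautological line bundle has first Stiefel-Whitney class $\xi_n$.  Thus $H^*(J_n; \Z_2)$ is a free module over $H^*(J_{n-1}; \Z_2)$ with basis $\{1, \xi_n\}$, and $(\xi_n)^2 = \xi_n \xi_{n-1}$.  By induction, $(\xi_n)^n = \xi_n (\xi_{n-1})^{n-1} \neq 0$.

Conjugation by the reflection $y_1 \mapsto -y_1$ inverts $s_1$ and fixes the other generators.  By \eqref{E:Bott}, these have order at most two in the abelianisation.
\end{proof}

Let $J = J_4 \x J_2$, and denote by $\xi, \eta \in H^1(J;\Z_2)$ the characters $\xi_4$ and $\xi_2$ of the two factors.  Let $\iota$ be an automorphism of $J$ inducing inversion on the abelianisation, and define
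$$
\vphi : J \to V_0 \,; \quad h \mapsto \diag\big( (-1)^{\xi(h)}, (-1)^{\eta(h)}, (-1)^{\xi(h) + \eta(h)} \big).
$$
The mapping torus of the cyclic permutation of the factors of $(\R^6/J)^3$ is a closed, flat manifold of dimension $19$.  Its fundamental group is the Bieberbach group
$$
\Pi_2 = J^3 \rtimes \langle \theta \rangle, \qquad \theta \, (h_1, h_2, h_3) \, \theta^{-1} = (h_3, h_1, h_2),
$$
where $\theta$ has infinite order.  Since $V_0$ is abelian and $a^3 = 1$, there is a homomorphism $\Pi_2 \to \SO(3)$ given by
\begin{equation}
\label{E:rho2}
(h_1, h_2, h_3) \mapsto \vphi(h_1) \cdot a \vphi(h_2) a^{-1} \cdot a^2 \vphi(h_3) a^{-2}, \qquad \theta \mapsto a.
\end{equation}

\begin{lem}
\label{L:Euler}
Let $\Delta = \{ (h, \iota(h), 1) \mid h \in J \} \In \Pi_2$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item For the action on $\Sigma$ given by \eqref{E:rho2}, the class $e \in H^6(\Delta; \Z_2)$ is non-zero.
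\item Every homomorphism $\psi : \Pi_2 \to \Or(2)$ is trivial on $\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Identify $\Delta$ with $J$.  Note that $\vphi \circ \iota = \vphi$, and that the product of the three conjugates of an element of $V_0$ under $\langle a \rangle$ is trivial.  Thus \eqref{E:rho2} restricts on $\Delta$ to $h \mapsto a^2 \vphi(h) a^{-2}$, which is conjugate to $\vphi$.  Since $\eta^3 = 0$, Lemmas \ref{L:compare}(a) and \ref{L:Bott} yield
$$
e = \big( \xi \, \eta \, (\xi + \eta) \big)^2 = \xi^4 \eta^2 + \xi^2 \eta^4 = \xi^4 \eta^2 \neq 0.
$$

For (b), observe first that the rotation $r = \psi(\theta^2) \in \SO(2)$ centralises $\psi(J^3)$.  This is clear if $\psi(J^3) \In \SO(2)$.  Otherwise, the image of one of the three factors contains a reflection $s$.  Then $r s r^{-1} = r^2 s$ lies in the image of another factor, hence commutes with $s$, and so $r^4 = 1$.  On the other hand, $\theta^6$ is central in $\Pi_2$, so that $r^3$ commutes with $s$ and $r^6 = 1$.  Therefore $r = \pm 1$, which is central in $\Or(2)$.

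As $\theta^2$ permutes the three factors cyclically, $\psi$ restricts on each of them to the same homomorphism $\psi_0 : J \to \Or(2)$.  Distinct factors commute, so $\psi_0$ has abelian image.  Consequently, $\psi(h, \iota(h), 1) = \psi_0(h) \, \psi_0(\iota(h)) = 1$.
\end{proof}

\subsection{The manifold \texorpdfstring{$M^{30}$}{M}} \hspace*{1mm}\\
\label{SS:M}

Let $\Pi = \Pi_1 \x \Pi_2$, a Bieberbach group of dimension $25$, and let
$$
\rho_0 : \Pi \to G = \Or(2) \x \SO(3)
$$
be the product of the homomorphisms \eqref{E:rho1} and \eqref{E:rho2}.  Define
$$
M^{30} = (\Sigma \x \R^{25}) / \Pi,
$$
where $\Pi$ acts diagonally.  This is a closed manifold with fundamental group $\Pi$, and is a flat $\Sigma$-bundle over $B\Pi = \R^{25}/\Pi$.

\begin{lem}
\label{L:nonneg}
The manifold $M^{30}$ admits a smooth metric of non-negative sectional curvature.
\end{lem}

\begin{proof}
The group $\Pi$ acts freely and properly discontinuously on $\Sigma \x \R^{25}$, and preserves the product of $g_{GZ}$ with the Euclidean metric.
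\end{proof}

Dividing first by the translations in the kernel of $\rho_0$ exhibits $M^{30}$ as the quotient of the cohomogeneity-one manifold $\Sigma \x T^{25}$ by a finite subgroup of $G \x \Isom(T^{25})$ acting freely.  As in \cite{GKS}, the quotient is the total space of a Seifert fibration, in this case over the orbifold $\Sigma/\rho_0(\Pi)$ and with flat fibres.


\section{Non-negatively curved metrics on \texorpdfstring{$M^{30}$}{M}}
\label{S:Metrics}

\subsection{Two commuting groups of isometries} \hspace*{1mm}\\
\label{SS:Groups}

The first step is to recover some symmetry from the homotopy type.

\begin{prop}
\label{P:groups}
Let $X$ be a closed manifold of non-negative curvature which is homotopy equivalent to $M^{30}$, and let $N \x \R^k$ be its universal cover, as in Theorem \ref{T:CG}.  Then $N$ is homotopy equivalent to $\sph^5$, and there are finite groups $K, L \In \Isom(N)$ satisfying the hypotheses of Theorem \ref{T:thmC}.
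\end{prop}

\begin{proof}
A homotopy equivalence $M^{30} \to X$ identifies the deck group of $X$ with $\Pi$, and lifts to a $\Pi$-equivariant homotopy equivalence $\Sigma \x \R^{25} \to N \x \R^k$.  In particular, the closed manifold $N$ is a homotopy $5$-sphere.  Let $f : \Sigma \x \R^{25} \to N$ be the first component of the lift, and let $\rho' : \Pi \to \Isom(N)$ be the first component of the deck action.  Then
$$
\Sigma \x \R^{25} \to N \x \R^{25} \,; \quad (x, y) \mapsto (f(x,y), y)
$$
descends to a fibrewise map of degree $\pm 1$ between the spherical fibrations over $B\Pi$ defined by $\rho_0$ and $\rho'$.  By Lemma \ref{L:finite}, $\rho'$ can be deformed to a homomorphism $\rho : \Pi \to \Isom(N)$ with finite image.  The deformation defines a bundle over $B\Pi \x [0,1]$, so the bundles defined by $\rho'$ and $\rho$ are isomorphic.  It follows that $\rho$ and $\rho_0$ have the same classes $w$, $e$ and $q$ on every subgroup of $\Pi$ on which these are defined.

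Set $L = \rho(\Pi_1)$ and $K = \rho(\Pi_2)$.  These finite groups centralise one another, and the equality of the orientation characters yields (i).  The Wu class of $\rho(\Pi_1^+)$ pulls back to the non-zero class of Lemma \ref{L:Wu}, so (ii) follows from Lemma \ref{L:detect}(b).  Similarly, the Euler class of $\rho(\Delta)$ pulls back to the non-zero class of Lemma \ref{L:Euler}(a).  By Lemma \ref{L:detect}(a), a Sylow $2$-subgroup $P$ of $\rho(\Delta)$ has no common fixed point.  By Lemma \ref{L:Euler}(b), every homomorphism $K \to \Or(2)$ is trivial on $\rho(\Delta)$, and hence on $P$.  This proves (iii).
\end{proof}

\subsection{The fixed-point sets of \texorpdfstring{$L$}{L}} \hspace*{1mm}\\
\label{SS:FixL}

In this subsection and the next, $N$, $K$, $L$ and $P$ are as in Theorem \ref{T:thmC}.  The fixed-point set of every subgroup of $L$ is $K$-invariant, and hypothesis (iii) leaves few possibilities for such a set.

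\begin{lem}
\label{L:noinv}
The group $K$ leaves invariant none of the following:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item a set of two points, or a smoothly embedded circle, in $N$;
\item a pair of closed submanifolds $Y' \In Y \In N$, where $Y$ is a rational homology sphere of dimension $3$ or $5$, and $Y'$ is a rational homology sphere of codimension one in $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (a), the isometric action of $K$ on the invariant set defines a homomorphism to $\Z_2 \In \Or(2)$ or to $\Or(2)$.  Thus $P$ would fix the set pointwise.

In case (b), $Y'$ is two-sided in $Y$, since both are orientable, and it separates $Y$, since $b_1(Y) = 0$.  Each of the two closed sides is an odd-dimensional manifold with boundary $Y'$, so has Euler characteristic $\frac12 \chi(Y') = 1$.  The action of $K$ on the set of sides defines a homomorphism to $\Z_2$.  Hence $P$ preserves each side and, by (F2), would have a fixed point there.
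\end{proof}

\begin{lem}
\label{L:ctau}
There are an element $c \in L$ of order three and an orientation-reversing involution $\tau \in L$ normalising $\langle c \rangle$, such that $Z = N^c$ is a rational homology $3$-sphere and $S = N^\tau$ is diffeomorphic to $\sph^2$.
\end{lem}

\begin{proof}
By (F3) and Lemma \ref{L:noinv}(a), every non-trivial $3$-subgroup $Q \In L$ has $n(Q) \in \{-1, 3\}$.  Suppose that $Q \cong \Z_3 \x \Z_3$.  If $n(Q) = 3$, then the Borel formula reads $2 = 0$, while if $n(Q) = -1$, it shows that $6$ is a multiple of $4$.  Hence there is no such subgroup, and the Sylow $3$-subgroups of $L$ are cyclic.

By (ii), there is an element $c \in L$ of order three with a fixed point, and then $Z = N^c$ is a rational homology $3$-sphere.  Let $R$ be a Sylow $3$-subgroup containing $c$.  It lies in the normal subgroup $L^+$ of orientation-preserving elements, so the Frattini argument shows that $L$ is generated by $L^+$ and the normaliser of $R$.  By (i), this normaliser contains an orientation-reversing element.  A suitable odd power $\tau$ of it still reverses the orientation, and has order a power of two.  As $R$ is cyclic, $\tau$ normalises $\langle c \rangle$.

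By (F1) and (F3), $S = N^\tau$ is a non-empty $\Z_2$-homology sphere of dimension $0$, $2$ or $4$.  Lemma \ref{L:noinv}(a) excludes dimension $0$, and Lemma \ref{L:noinv}(b), applied to $S \In N$, excludes dimension $4$.  Therefore $S \cong \sph^2$.  Finally, $N^{\tau^2}$ is a $\Z_2$-homology sphere of odd dimension which contains $S$.  By Lemma \ref{L:noinv}(b) it is not three-dimensional, and so $\tau^2 = 1$.
\end{proof}

Both $Z$ and $S$ are totally geodesic and invariant under $K$ and $\tau$.

\begin{lem}
\label{L:ZS}
The involution $\tau$ preserves the orientation of $Z$, and $\tau c \tau = c^{-1}$.  Moreover, either $S$ is a banded sphere or $Z \cap S = \varnothing$.
\end{lem}

\begin{proof}
Suppose that $\tau$ reverses the orientation of $Z$.  By (F1), the set $Z^\tau = Z \cap S$ then has Euler characteristic $2$, and its components have dimension $0$ or $2$.  Thus it consists of two points, or else $S \In Z$.  Both are ruled out by Lemma \ref{L:noinv}.

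Hence $\tau$ preserves the orientation of $Z$, and reverses that of its normal bundle.  Now $c$ rotates the oriented normal planes through a constant angle $\pm 2\pi/3$, and $\tau c \tau$ rotates them through the opposite angle.  Therefore $\tau c \tau = c^{-1}$.

By (F1) again, and since $\dim S < \dim Z$, the $K$-invariant set $Z \cap S$ is a disjoint union of simple, closed geodesics.  By Lemma \ref{L:noinv}(a), their number is not one.
\end{proof}

\subsection{The fixed-point sets of \texorpdfstring{$K$}{K}} \hspace*{1mm}\\
\label{SS:FixK}

In view of Lemma \ref{L:ZS}, it will be assumed in this subsection that
\begin{equation}
\label{E:disjoint}
Z \cap S = \varnothing.
\end{equation}
This is the case which occurs for the action on $\Sigma$.

\begin{lem}
\label{L:effective}
The group $K$ acts effectively on $S$.
\end{lem}

\begin{proof}
If not, some $k \in K$ of prime order fixes $S$ pointwise.  As $k$ preserves the orientation, (F1) and (F3) show that $W = N^k$ is a rational homology $3$-sphere.  It is $L$-invariant and is separated by $S$.  Since $W^\tau = S$, the isometry $\tau$ interchanges the two sides, so each has half the volume of $W$.  The same is then true of the two sides of $cS \In W$.

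A point of $S \cap cS$ would be fixed by both $\tau$ and $c \tau c^{-1} = c^2 \tau$, hence by $c$.  By \eqref{E:disjoint}, there is no such point.  Consequently, one of the closed sides of $S$ is disjoint from $cS$, and is therefore contained in one of the open sides of $cS$.  The latter then has strictly larger volume, a contradiction.
\end{proof}

\begin{lem}
\label{L:Klein}
There is a subgroup $V \cong \Z_2 \x \Z_2$ of $K$ which acts freely on $Z$, and such that $N^{\tau\sigma} \cong \sph^2$ for each non-trivial $\sigma \in V$.
\end{lem}

\begin{proof}
By uniformisation, the effective action of $K$ on $S$ is equivalent to that of a finite subgroup of $\Or(3)$ on $\sph^2$.  By Lemma \ref{L:noinv}(a), this subgroup leaves no axis invariant.  Its image in $\Or(3)/\{\pm 1\} = \SO(3)$ is therefore the tetrahedral, octahedral or icosahedral group, and the commutator subgroup $[K,K] \In \SO(3)$ is, respectively, the Klein four-group, the tetrahedral group or the icosahedral group.  In each case, a Sylow $2$-subgroup of $[K,K]$ is a Klein four-group of rotations whose three involutions are conjugate in $K$.  Every homomorphism $K \to \SO(2)$ is trivial on $P$, so $P$ lies in $[K,K]$, and hence in one such four-group $V$.

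As $N^V \In N^P$ is empty, the Borel formula gives $6 = 3 (\dim N^\sigma + 1)$ for each non-trivial $\sigma \in V$.  Thus $N^\sigma$ is a circle.  It meets $S$ in the two poles of the rotation $\sigma|_S$.  The element $c$ commutes with $\sigma$ and has order three, so it acts on this circle either trivially or freely.  By \eqref{E:disjoint} it moves the poles.  Hence $N^\sigma \cap Z = \varnothing$, and $V$ acts freely on $Z$.

At a pole $p \in S \cap N^\sigma$, the differentials of $\tau$ and $\sigma$ preserve $T_pS$ and its orthogonal complement.  In a suitable basis, they are
$$
d\tau_p = \diag(1,1,-1,-1,-1) \quad \text{and} \quad d\sigma_p = \diag(-1,-1,1,-1,-1).
$$
Their product has a two-dimensional fixed space.  By (F3), $N^{\tau\sigma} \cong \sph^2$.
\end{proof}

\subsection{The totally geodesic sphere} \hspace*{1mm}\\
\label{SS:Proofs}

All of the ingredients for the main results are now in place.

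\begin{proof}[Proof of Theorem \ref{T:thmC}]
Let $c$, $\tau$, $Z$ and $S$ be as in Lemma \ref{L:ctau}.  If $S$ is a banded sphere, there is nothing to prove.  Otherwise, \eqref{E:disjoint} holds by Lemma \ref{L:ZS}, and there is a subgroup $V \In K$ as in Lemma \ref{L:Klein}.

Being totally geodesic, the rational homology sphere $Z$ has non-negative curvature.  By Lemma \ref{L:three}, the group $\langle \tau \rangle \x V \cong (\Z_2)^3$ does not act freely on it.  Neither $\tau$ nor any non-trivial element of $V$ has a fixed point in $Z$.  Hence there is a non-trivial $\sigma \in V$ for which the totally geodesic $2$-sphere $S' = N^{\tau\sigma}$ meets $Z$.

By (F1), the fixed-point-free isometries $\tau|_Z$ and $\sigma|_Z$ preserve the orientation of $Z$, and so does their product.  Therefore $Z \cap S' = Z^{\tau\sigma}$ is a non-empty, disjoint union of simple, closed geodesics of $S'$.  The group $V$ acts freely on this set.  Since $\Z_2 \x \Z_2$ cannot act freely on a circle, there are at least two components, and $S'$ is a banded sphere.
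\end{proof}

\begin{proof}[Proof of Theorem \ref{T:thmB}]
Part (a) is Lemma \ref{L:nonneg}.  Given a complete manifold as in (b), let $X$ be the closed, totally geodesic submanifold provided by Theorem \ref{T:CG}.  By Proposition \ref{P:groups} and Theorem \ref{T:thmC}, the compact factor $N$ of the universal cover of $X$ contains a totally geodesic banded sphere.  The covering projection restricts to a totally geodesic, isometric immersion of this sphere, and the conclusion follows from Lemma \ref{L:band}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:thmA}]
The closed manifold $M^{30} \x T^{n-30}$ admits a smooth metric of non-negative curvature.  An analytic one would lift to a complete, analytic metric of non-negative curvature on $M^{30} \x \R^{n-30}$, contrary to Theorem \ref{T:thmB}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Ricci}]
By a theorem of Bando \cite{Ba}, a solution of the Ricci flow on a closed manifold is real-analytic, with respect to its normal coordinates, at each positive time.  By Theorem \ref{T:thmA}, it cannot have non-negative sectional curvature at such a time.
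\end{proof}

\begin{rem}
The proof of Theorem \ref{T:thmA} applies to every manifold with a covering space homotopy equivalent to $M^{30}$.  For example, letting $\Pi$ act on an additional circle factor by reflections, via the orientation character of $M^{30}$, yields an orientable example of dimension $31$.
\end{rem}


\begin{thebibliography}{GKS}

\bibitem[Ba]{Ba} S.\ Bando, \emph{Real analyticity of solutions of Hamilton's equation}, Math.\ Z.\ \textbf{195} (1987), 93--97.

\bibitem[BeK]{BeK} I.\ Belegradek and V.\ Kapovitch, \emph{Topological obstructions to nonnegative curvature}, Math.\ Ann.\ \textbf{320} (2001), 167--190.

\bibitem[BK]{BK} R.\ G.\ Bettiol and A.\ M.\ Krishnan, \emph{Four-dimensional cohomogeneity one Ricci flow and nonnegative sectional curvature}, Comm.\ Anal.\ Geom.\ \textbf{27} (2019), 511--527.

\bibitem[BW]{BW} C.\ B\"ohm and B.\ Wilking, \emph{Nonnegatively curved manifolds with finite fundamental groups admit metrics with positive Ricci curvature}, Geom.\ Funct.\ Anal.\ \textbf{17} (2007), 665--681.

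\bibitem[Bo]{Bo} A.\ Borel, \emph{Seminar on transformation groups}, Ann.\ of Math.\ Studies \textbf{46}, Princeton Univ.\ Press, 1960.

\bibitem[Br]{Br} G.\ E.\ Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[Bri]{Bri} E.\ Brieskorn, \emph{Beispiele zur Differentialtopologie von Singularit\"aten}, Invent.\ Math.\ \textbf{2} (1966), 1--14.

\bibitem[Ch]{Ch} J.\ Cheeger, \emph{Some examples of manifolds of nonnegative curvature}, J.\ Differential Geom.\ \textbf{8} (1973), 623--628.

\bibitem[CG]{CG} J.\ Cheeger and D.\ Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann.\ of Math.\ \textbf{96} (1972), 413--443.

\bibitem[GKS]{GKS} S.\ Goette, M.\ Kerin and K.\ Shankar, \emph{Highly connected $7$-manifolds and non-negative sectional curvature}, Ann.\ of Math.\ \textbf{191} (2020), 829--892.

\bibitem[GZ]{GZ} K.\ Grove and W.\ Ziller, \emph{Curvature and symmetry of Milnor spheres}, Ann.\ of Math.\ \textbf{152} (2000), 331--367.

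\bibitem[Ha]{Ha} R.\ S.\ Hamilton, \emph{Four-manifolds with positive curvature operator}, J.\ Differential Geom.\ \textbf{24} (1986), 153--179.

\bibitem[HLY]{HLY} Y.-H.\ He, Z.\ Liu and S.-T.\ Yau, \emph{Positive sectional curvature on all smooth $7$-spheres}, preprint (2026), arXiv:2609.29426.

\bibitem[KM]{KM} Y.\ Kamishima and M.\ Masuda, \emph{Cohomological rigidity of real Bott manifolds}, Algebr.\ Geom.\ Topol.\ \textbf{9} (2009), 2479--2502.

\bibitem[LS]{LS} L.\ Lempert and R.\ Sz\H{o}ke, \emph{Global solutions of the homogeneous complex Monge-Amp\`ere equation and complex structures on the tangent bundle of Riemannian manifolds}, Math.\ Ann.\ \textbf{290} (1991), 689--712.

\bibitem[MS]{MS} J.\ W.\ Milnor and J.\ D.\ Stasheff, \emph{Characteristic classes}, Ann.\ of Math.\ Studies \textbf{76}, Princeton Univ.\ Press, 1974.

\bibitem[OW]{OW} M.\ \"Ozaydin and G.\ Walschap, \emph{Vector bundles with no soul}, Proc.\ Amer.\ Math.\ Soc.\ \textbf{120} (1994), 565--567.

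\bibitem[To]{To} B.\ Totaro, \emph{Complexifications of nonnegatively curved manifolds}, J.\ Eur.\ Math.\ Soc.\ \textbf{5} (2003), 69--94.

\bibitem[VZ]{VZ} L.\ Verdiani and W.\ Ziller, \emph{Concavity and rigidity in non-negative curvature}, J.\ Differential Geom.\ \textbf{97} (2014), 349--375.

\bibitem[Wi]{Wi} B.\ Wilking, \emph{On fundamental groups of manifolds of nonnegative curvature}, Differential Geom.\ Appl.\ \textbf{13} (2000), 129--165.

\bibitem[Wo]{Wo} J.\ A.\ Wolf, \emph{Spaces of constant curvature}, 6th ed., AMS Chelsea, 2011.

\bibitem[Zi]{Zi} W.\ Ziller, \emph{Examples of Riemannian manifolds with non-negative sectional curvature}, Surv.\ Differ.\ Geom.\ \textbf{11}, Int.\ Press, 2007, 63--102.

\end{thebibliography}

\end{document}
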